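\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}{\mathbf c}
\newcommand{\kk}{\mathsf k}
\newcommand{\Fg}{F_{\rm geo}}
\allowdisplaybreaks[2]
\setlist{nosep}
\title{Complete conformal metrics of constant positive scalar curvature with prescribed closed singular sets}
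\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $(M^n,g)$ be a closed connected Riemannian manifold, $n\ge3$, and let $\Lambda$ be a nonempty proper closed subset. We prove that $M\setminus\Lambda$ carries a complete conformal metric of scalar curvature $n(n-1)$ if and only if the Yamabe constant of $g$ is positive, the Bessel capacity $C_{1+2/n,\,n/2}$ of $\Lambda$ is zero, and $(M,\Lambda)$ is not conformally the round sphere with one point. No regularity of $\Lambda$, conformal flatness or nondegeneracy is assumed. The metric is built from countably many towers of bubbles, placed according to discrete equilibrium measures for a Wolff potential.
\end{abstract}

\section{Introduction}

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold with $n\ge3$, and let $\Lambda\subset M$ be closed, with $\emptyset\ne\Lambda\ne M$. We determine exactly when the equation
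\begin{equation}\label{eq:yamabe}
-\frac{4(n-1)}{n-2}\Delta_gu+R_gu=n(n-1)u^{(n+2)/(n-2)}
\end{equation}
has a smooth positive solution on $M\setminus\Lambda$ for which $u^{4/(n-2)}g$ is complete.

Most earlier work concerns the round sphere. There a single point is excluded by the classification theorem of Caffarelli, Gidas and Spruck \cite{CGS}. Schoen \cite{Schoen} constructed solutions for all other finite sets and for certain infinite sets; see also Mazzeo and Pacard \cite{MP99}. Submanifolds were treated by Mazzeo and Smale \cite{MS}, by Pacard \cite{Pacard} in the critical dimension $(n-2)/2$, and by Mazzeo and Pacard \cite{MP96}. Recently Li and Zhang \cite{LZ} answered a question of Schoen by proving existence for every closed $\Lambda\subset\Sph^n$ with at least two points and $\dim_{\rm H}\Lambda<(n-2)/2$. Their theorem leaves open the critical dimension and other backgrounds.

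On a general manifold, Byde \cite{Byde} and Silva Santos \cite{Santos} produced isolated singularities under flatness or nondegeneracy hypotheses. Chen and Ma \cite{CM} removed these hypotheses for finite sets of at least two points, in every conformal class with $Y(M,[g])>0$. Han, Jiang, Wang, Xiong and Zhang \cite{HJWXZ} have announced existence, with Fowler asymptotics, for every nonempty finite set outside the round class.

Necessary conditions go back to Schoen and Yau \cite{SY}. Ma and Qing \cite{MQ} showed on any background that a complete conformal metric of nonnegative scalar curvature forces $\dim_{\rm H}\Lambda\le(n-2)/2$. Labutin \cite{Labutin} characterized the singular sets for negative curvature by a Wiener test. Karakhanyan \cite{Kar} characterized those for zero curvature on the sphere by the vanishing of the Bessel capacity $C_{1+2/n,\,n/2}$. By the theorem of Hedberg and Wolff \cite{HW}, \cite[Section~4.5]{AH}, this capacity vanishes on $\Lambda$ exactly when $\Lambda$ supports no nonzero finite measure $\nu$ for which
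\begin{equation}\label{eq:wolff}
y\longmapsto\int_0^\infty\Big(\frac{\nu(B(y,t))}{t^{n-2}}\Big)^{2/(n-2)}dt
\end{equation}
is bounded on $M$. We then say that $\Lambda$ has \emph{zero capacity}; only this formulation is used below. We show that the same condition governs constant positive curvature, on every closed manifold.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a smooth closed connected Riemannian manifold with $n\ge3$, and let $\Lambda$ be a nonempty proper closed subset. Consider the following statements.
\begin{enumerate}[label=\rm(\alph*)]
\item $M\setminus\Lambda$ has a complete metric, conformal to $g$, of scalar curvature $n(n-1)$.
\item $M\setminus\Lambda$ has a complete metric, conformal to $g$, of nonnegative scalar curvature.
\item $Y(M,[g])>0$ and $\Lambda$ has zero capacity.
\end{enumerate}
If $(M,[g])$ is the round conformal sphere and $\Lambda$ is one point, then {\rm(b)} and {\rm(c)} hold and {\rm(a)} fails. In every other case the three statements are equivalent.
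\end{theorem}

If \eqref{eq:wolff} is bounded, then $t^{-(n-2)/2}\nu(B(y,t))\to0$ as $t\to0$ at every $y$. Hence $\nu$ vanishes on sets of finite $(n-2)/2$-dimensional Hausdorff measure, and we obtain the following.

\begin{corollary}
Suppose $Y(M,[g])>0$. Then {\rm(a)} holds for every nonempty closed set of $\sigma$-finite $(n-2)/2$-dimensional Hausdorff measure, except for one point in the round conformal sphere.
\end{corollary}

This contains the existence statements of \cite{CM} and \cite{LZ} and the one announced in \cite{HJWXZ}. We make no assertion about Fowler asymptotics, or about the equation across $\Lambda$ in the sense of distributions.

The solution is a perturbation of a sum of bubbles, arranged in towers over countably many points of $\Lambda$. The towers are placed in stages. Each stage follows a discrete equilibrium measure for \eqref{eq:wolff} and adds a fixed amount of length near $\Lambda$. Length is measured by the Wolff potential, whereas the nonlinear error is bounded by its square. This is why zero capacity suffices.

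We do not solve the equation after each stage. One Lyapunov--Schmidt reduction, uniform in the number of bubbles, treats all stages together, and Brouwer's theorem solves the reduced equations. No nondegeneracy therefore has to be propagated. The curvature of $g$ exerts a force on the first bubble of each tower. Although the vanishing order of the Weyl tensor may vary along $\Lambda$, we show that this force has the required direction after a uniformly bounded change of scale.

Several ideas come from earlier work. Balancing weakly interacting bubbles is due to Schoen \cite{Schoen}, and towers replace Delaunay ends in \cite{ADGW}. Insertion in stages, with a fixed gain of length and with errors measured relative to positive potentials, is the strategy of Li and Zhang \cite{LZ}; the potential inequalities involved go back to Kalton and Verbitsky \cite{KV}. From Chen and Ma \cite{CM} we take the zero background solution and the division into subcritical, logarithmic and mass terms. The quadratic form in Section~\ref{sec:geo} is the one used there and in \cite{Brendle,KMS}. The implication from (b) to (c) follows the approach of \cite{Kar,MQ}. The positive mass theorem is needed at one point of $\Lambda$ at most.

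Section~\ref{sec:wolff} proves necessity and constructs the equilibrium measures. Section~\ref{sec:bubbles} introduces the bubbles, and Section~\ref{sec:projected} solves the projected equation. Sections~\ref{sec:geo} and~\ref{sec:towers} compute the forces due to the metric and along a tower. Section~\ref{sec:final} chooses the configuration and completes the proof.

\section{Wolff potentials and the necessary condition}\label{sec:wolff}

Set $a=(n-2)/2$, $p=1+2/a$ and
$$
L=L_g=\frac1{n(n-2)}\Big(-\Delta_g+\frac{n-2}{4(n-1)}R_g\Big),\qquad
\gamma=\int_{\R^n}(1+|y|^2)^{-a-2}dy.
$$
If $u>0$ solves $Lu=u^p$, then $4u^{2/a}g$ has scalar curvature $n(n-1)$. When $Y(M,[g])>0$, the inverse $\G=L^{-1}$ has a symmetric kernel $G\asymp d^{-2a}$, where $d$ is the distance. Moreover $|\nabla G|\le Cd^{-2a-1}$, and $d^{2a}G\to1/\gamma$ uniformly as $d\to0$. A \emph{potential} is a function $\G\nu$ with $\nu\ge0$. The triangle inequality gives $G(x,w)G(w,y)\le CG(x,y)(G(x,w)+G(w,y))$. Therefore
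\begin{equation}\label{eq:3G}
\G(\psi B)\le C\|\G\psi\|_\infty B\qquad\text{for $\psi\ge0$ and every potential $B$.}
\end{equation}

For a finite measure $\mu$ and $\rho\ge0$, define
$$
w_\mu(y,t)=\int\max\{t,d(y,y')\}^{-2a}d\mu(y'),\qquad
\W_\rho\mu(y)=\int_\rho^\infty w_\mu(y,t)^{1/a}dt .
$$
Since $t^aw_\mu(y,t)\asymp\sum_{j\ge0}2^{-ja}(2^jt)^{-a}\mu(B(y,2^jt))$, the function $\W_0\mu$ is comparable to the potential \eqref{eq:wolff} of $\mu$.

\begin{proposition}\label{prop:necessary}
Statement {\rm(b)} of Theorem~\ref{thm:main} implies {\rm(c)}.
\end{proposition}

\begin{proof}
Let $\hat g=u^{2/a}g$ be complete on $\Omega=M\setminus\Lambda$, with $Lu\ge0$. We first show that $u\to\infty$ at $\Lambda$. Fix $k>0$. The function $v=(k-u)_+$ satisfies $-\Delta v\le Ck$ weakly in $\Omega$. Given $x\in\Omega$, let $D_j$ be the $\hat g$-ball about $x$ of radius $\frac12+2^{-j-1}$, and let $E_j=D_j\cap\{v>\frac k2(1-2^{-j})\}$. By completeness, a cutoff between $D_{j+1}$ and $D_j$ has compact support in $\Omega$. On $\{v>0\}$ its $g$-gradient can be taken at most $C2^jk^{1/a}$. The Caccioppoli inequality and the Sobolev inequality of $(M,g)$ give, for $g$-volumes,
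$$
|E_{j+1}|\le C_k^{\,j+1}|E_j|^{n/(n-2)}.
$$
Thus $|E_j|\to0$, and $u(x)\ge k/2$, if $|D_0|$ is small enough. As $x\to\Lambda$, the ball $D_0$ leaves every compact subset of $\Omega$, so $|D_0|\to0$. This proves the claim.

Let $\varphi>0$ be a first eigenfunction of $L$. The quotient $u/\varphi$ attains its minimum in $\Omega$. If the eigenvalue were nonpositive, the strong maximum principle would make the quotient constant on a component of $\Omega$, which is impossible. Hence $Y(M,[g])>0$. Put $u=\infty$ on $\Lambda$. The functions $\min\{u,k\varphi\}$ are supersolutions on $M$, and so are potentials. Their masses are bounded by $C\inf u$. Letting $k\to\infty$ gives $u=\G\mu$ almost everywhere, for a finite measure $\mu$.

Suppose a nonzero measure $\nu$ on $\Lambda$ has bounded $\W_0\nu$. By differentiation of measures, there are $y\in\Lambda$ and $C_y$ such that $\mu(B(y,t))\le C_y\nu(B(y,t))$ for all $t$. Then $\W_0\mu(y)<\infty$. Since $1/a<n/(n-2)$, the inequalities of Minkowski and H\"older give $\int_{B(y,t)}u^{1/a}\le Ct^nw_\mu(y,t)^{1/a}$. Consequently
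$$
\int_Mu^{1/a}d(y,\cdot)^{1-n}\le C\,\W_0\mu(y)<\infty .
$$
So $u^{1/a}$ is integrable along some short geodesic issuing from $y$. Start at a point of this geodesic in $\Omega$ and move toward $y$ until $\Lambda$ is first met. This is a divergent curve of finite $\hat g$-length, a contradiction.
\end{proof}

From now on we assume (c). We use Brouwer's theorem in the following form. Let $F$ be a continuous vector field on a finite product of compact intervals and closed balls, and let $\Pi$ be the nearest-point projection onto this product. At a fixed point of $v\mapsto\Pi(v+F(v))$, each component of $F$ is either zero or an outward normal of the corresponding factor. We call such a point an \emph{equilibrium} of $F$.

\begin{lemma}\label{lem:equilibrium}
Let $E\subset\Lambda$ be compact and nonempty. For each $\rho>0$ there is a measure $\mu_\rho=\sum\mu_i\delta_{x_i}$, carried by a $\rho$-separated subset of $E$, such that
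$$
0<\mu_i\le\rho^a,\qquad \W_\rho\mu_\rho\le4\ \text{ on }M,\qquad \W_\rho\mu_\rho\ge\tfrac14\ \text{ on }E .
$$
Moreover $\mu_\rho(M)\to0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Take a maximal $\rho$-separated set $\{x_i\}\subset E$ and an equilibrium of $F_i=1-\W_\rho\mu(x_i)$ on the cube $0\le\mu_i\le(2\rho)^a$. Since $\W_\rho\mu(x_i)\ge\mu_i^{1/a}/\rho$, it does not lie on an upper face. Thus $\W_\rho\mu(x_i)\ge1$, with equality if $\mu_i>0$, and $\mu_i\le\rho^a$. If $d(y,x_i)\le\rho\le t$, then $w_\mu(y,t)\ge4^{-a}w_\mu(x_i,t)$. If $x_i$ is a point of the support nearest to $y$, then $w_\mu(y,t)\le4^aw_\mu(x_i,t)$. This gives both bounds, and we discard the points of zero mass.

The upper bound also bounds $\mu_\rho(M)$. By Fatou's lemma, any weak limit $\nu$ as $\rho\to0$ satisfies $\W_0\nu\le4$. Hence $\nu=0$.
\end{proof}

\begin{lemma}\label{lem:KV}
For $\rho>0$, the function $w=w_\nu(\cdot,\rho)$ satisfies $\G(w^p)\le C\|\W_\rho\nu\|_\infty^2\,w$.
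\end{lemma}

\begin{proof}
We have
$$
w(y)^p=2ap\int_\rho^\infty w_\nu(y,t)^{2/a}\,\nu(B(y,t))\,t^{-2a-1}dt .
$$
If $d(x,y)\le t$, then $w_\nu(y,t)\le Cw_\nu(x,t)$. For $t\ge\rho$ we also have $\int_{B(x,t)}G(y_0,\cdot)\le Ct^n\max\{\rho,d(x,y_0)\}^{-2a}$. By Fubini's theorem,
$$
\G(w^p)(y_0)\le Cw(y_0)\sup_x\int_\rho^\infty t\,w_\nu(x,t)^{2/a}dt .
$$
Finally $t\,w_\nu(x,t)^{1/a}\le4\int_t^{2t}w_\nu(x,t')^{1/a}dt'\le4\W_\rho\nu(x)$.
\end{proof}

\section{Conformal normalization and the bubbles}\label{sec:bubbles}

At each $x\in M$, take conformal normal coordinates of a fixed high order \cite[Section~5]{LP}, and divide the metric near $x$ by the $n$th root of its determinant. After a fixed rescaling of $g$, this gives a conformal metric $g_x=\varphi_x^{2/a}g$ on $M$, with $\varphi_x(x)=1$, and coordinates $y$ centered at $x$ in which
\begin{equation}\label{eq:gauge}
g_x=e^h\ \text{ on }\{|y|<3\},\qquad \tr h=0,\qquad h=O(|y|^2),\qquad hy=O(|y|^{2n}).
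\end{equation}
The construction solves finitely many linear equations for jets, so the derivative bounds used below are uniform in $x$. On the round conformal sphere we use stereographic coordinates, with $h=0$. Let $H=\sum_{2\le d\le a}H_d$ be the Taylor polynomial of $h$ through degree $a$. Its homogeneous parts satisfy $\tr H_d=0$ and $H_dy=0$.

A \emph{bubble} $z$ consists of a base point $x$, a small scale $s>0$ and a vector $\zeta\in\R^n$ with $|\zeta|\le R_0$. Constants may depend on $R_0$, which is fixed in Proposition~\ref{prop:geo}. With a fixed radial cutoff $\chi$, equal to one for $|y|\le1$ and zero for $|y|\ge2$, put
$$
(\xi,\lambda)=\frac{s\,(\zeta,1)}{1+|\zeta|^2},\qquad
\U_z=\Big(\frac{\lambda}{\lambda^2+|y-\xi|^2}\Big)^a,\qquad
U_z=\varphi_x\chi\,\U_z,\qquad B_z=\G(U_z^p).
$$
Then $\U_z$ solves $L_{\rm e}\U_z=\U_z^p$ for the Euclidean metric $g_{\rm e}$, and $\U_z(0)=s^{-a}$. We write $\partial=(s\partial_s,\nabla_\zeta)$ and $\Psi_z=\partial(U_z^p)$, so that $\G\Psi_z=\partial B_z$. Vectors in $\R^{n+1}$ are split accordingly as $F=(F^{\rm s},F^{\rm c})$, and $\mathbf e_0=(1,0)$. All these constructions are conformally covariant. When working at one base point we therefore assume $g=g_x$.

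The bounds for $G$ give, with $d=d(x,\cdot)$,
\begin{equation}\label{eq:Bbounds}
B_z\asymp\G(B_z^p)\asymp\frac{s^a}{(s+d)^{2a}},\qquad
|\partial B_z|+(s+d)\big(|\nabla B_z|+|\nabla\partial B_z|\big)\le CB_z .
\end{equation}
As $s\to0$, the differences $B_z-\U_z$ and $\partial B_z-\partial\U_z$ are $o(B_z)$ on $|y|\le\ell s$, for each fixed $\ell$. In particular the Gram matrix $\int\Psi_z\otimes\partial B_z$ is uniformly positive definite. The \emph{interaction} of two bubbles is the symmetric quantity
$$
\eps(z,z')=\int U_z^pB_{z'}\asymp\int B_z^pB_{z'} .
$$
Since $B_z\le Cs^aG(x,\cdot)$, we have
\begin{equation}\label{eq:epsbound}
|\partial_z\eps(z,z')|\le C\eps(z,z')\le Cs^aB_{z'}(x).
\end{equation}

\begin{lemma}\label{lem:pair}
Let $\kappa=1/(1+3a)$. For every potential $B$ and every function $0\le\vartheta\le1$,
\begin{equation}\label{eq:pair}
\G(\vartheta B_z^{p-1}B)\le CB^{1-\kappa}\Big(B_z\int\vartheta B_z^pB\Big)^\kappa .
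\end{equation}
In particular, if $\int\vartheta B_z^{p+1}=o(1)$, then, uniformly in $z'$,
\begin{equation}\label{eq:small}
\G(\vartheta B_z^p)=o(1)B_z,\qquad \int\vartheta B_z^pB_{z'}=o(\eps(z,z')).
\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in M$ and $0<\delta\le1$. Let $E$ be the set of $w$ with $d(w,x)>s/\delta$ or $d(w,y)<\delta s$. Then $\|\G(1_EB_z^{p-1})\|_\infty\le C\delta^2$, so by \eqref{eq:3G} the set $E$ contributes at most $C\delta^2B(y)$. Outside $E$ we have $G(y,w)\le C\delta^{-4a}s^{-a}B_z(y)$ and $1\le C\delta^{-2a}s^aB_z(w)$. This part contributes at most $C\delta^{-6a}B_z(y)\int\vartheta B_z^pB$. The whole expression is also at most $CB(y)$, by \eqref{eq:3G}. Optimizing in $\delta$ proves \eqref{eq:pair}. For \eqref{eq:small}, take $B=B_z$ and then integrate against $U_{z'}^p$.
\end{proof}

For example, $\G|B_z^p-U_z^p|=o(1)B_z$ as $s\to0$.

\begin{lemma}\label{lem:interaction}
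Let $z'$ have base point $x'$, scale $s'$ and width $\lambda'$, and let $s\to0$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $s/(s'+d(x,x'))\to0$, then $\partial_z\eps(z,z')=\gamma B_{z'}(x)\,\partial(\lambda^a)+o(s^aB_{z'}(x))$.
\item If $x'=x$ and $s'/s\to0$, then $\partial_z\eps(z,z')=-a\gamma(\lambda'/s)^a\mathbf e_0+o((s'/s)^a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $\partial_z\eps=\int\Psi_zB_{z'}$ and note that $\int\Psi_z=\gamma\,\partial(\lambda^a)+o(s^a)$. On $|y|\le\ell s$ we have $B_{z'}=(1+o(1))B_{z'}(x)$, by \eqref{eq:Bbounds}. By \eqref{eq:small} and \eqref{eq:epsbound}, the remaining region contributes an arbitrarily small multiple of $s^aB_{z'}(x)$ when $\ell$ is large. For (ii), write $\partial_z\eps=\int U_{z'}^p\,\partial B_z$. The density $U_{z'}^p$ has mass $(\gamma+o(1))\lambda'^a$ and concentrates at scale $s'$, while $\partial B_z(x)=\partial(s^{-a})+o(s^{-a})$.
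\end{proof}

\section{The projected equation}\label{sec:projected}

Let $(z_i)_{i\in\I}$ be a finite family of bubbles. Write $B_i,U_i,\Psi_i,\eps_{ij}$ for the associated quantities, and put $W=\sum B_i$ and $\eps_i=\sum_{j\ne i}\eps_{ij}$. For weights $0<\theta_i\le1$, put $\omega=\sum\theta_iB_i$. The weights are \emph{$\eta$-admissible} if all scales are at most $\eta$ and
\begin{equation}\label{eq:admissible}
\G\Big(\sum_i\theta_i(W^{p-1}-B_i^{p-1})B_i\Big)\le\eta\,\omega,\qquad
\sum_{j\ne i}\eps_{ij}\theta_j\le\eta\,\theta_i\quad(i\in\I).
\end{equation}
For $\eta\le1$ this implies $\G(W^{p-1}\omega)\le C\omega$. The family is \emph{$\eta$-separated} if the weights $\theta_i=1$ are $\eta$-admissible for each of its subfamilies. All estimates in this section are uniform in the number of bubbles, and $o(1)$ refers to $\eta\to0$ unless stated otherwise.

\subsection{Solution modulo the approximate kernel}

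\begin{lemma}\label{lem:linear}
There is $\eta_0>0$ with the following property. For $\eta_0$-admissible weights, $\psi\in C(M)$ and $\beta_i\in\R^{n+1}$, the system
$$
\phi-\G\Big(pW^{p-1}\phi+\sum\bc_i\cdot\Psi_i\Big)=\psi,\qquad \int\phi\Psi_i=\beta_i
$$
has a unique solution $(\phi,(\bc_i))$, and
$$
\|\phi/\omega\|_\infty+\max_i|\bc_i|/\theta_i\le C\big(\|\psi/\omega\|_\infty+\max_i|\beta_i|/\theta_i\big).
$$
\end{lemma}

\begin{proof}
By the Fredholm alternative it suffices to prove the estimate. Suppose it fails along a sequence with $\eta\to0$, on which the left side equals one and the bracket on the right tends to zero. Put $v=\phi/\omega$ and $\phi_i=\G(pvB_i^p+\theta_i^{-1}\bc_i\cdot\Psi_i)$. Then $|\phi_i|\le CB_i$, and the first inequality in \eqref{eq:admissible} gives
\begin{equation}\label{eq:decomp}
\phi=\sum\theta_i\phi_i+o(1)\,\omega .
\end{equation}
Choose any sequence of indices $i$. Both $\phi/\theta_i-\phi_i$ and $\phi/\theta_i-vB_i$ are bounded by $o(B_i)+C\sum_{j\ne i}\theta_jB_j/\theta_i$. The second inequality in \eqref{eq:admissible} therefore gives
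$$
\int B_i^p\,|vB_i-\phi_i|\to0,\qquad \int\phi_i\Psi_i\to0 .
$$
Rescale $z_i$ to unit scale. Along a subsequence, $\phi_i$ converges locally uniformly to a function $\phi_\infty=O(\U)$ satisfying
$$
L_{\rm e}\phi_\infty-p\,\U^{p-1}\phi_\infty=\bc\cdot\partial(\U^p),\qquad \int\phi_\infty\,\partial(\U^p)=0,
$$
where $\bc=\lim\bc_i/\theta_i$. Testing with $\partial\U$ gives $\bc=0$. The kernel of $L_{\rm e}-p\,\U^{p-1}$ in $\dot H^1(\R^n)$ is spanned by the components of $\partial\U$ \cite{BE}, so $\phi_\infty=0$. Hence $\int|v|B_i^{p+1}\to0$, and \eqref{eq:small} gives $\phi_i=o(1)B_i$. Since the indices were arbitrary, this holds uniformly in $i$, as does $\bc_i/\theta_i\to0$. Now \eqref{eq:decomp} contradicts the normalization.
\end{proof}

\begin{proposition}\label{prop:projected}
For an $\eta$-separated family with $\eta$ small, there is a unique solution of
\begin{equation}\label{eq:projected}
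Lu=u^p+\sum\bc_i\cdot\Psi_i,\qquad \int(u-W)\Psi_i=0,
\end{equation}
with $\|u/W-1\|_\infty$ below a fixed small constant. It satisfies $u=(1+o(1))W$ and $\max|\bc_i|=o(1)$, and it depends continuously on the scales and the vectors $\zeta_i$.
\end{proposition}

\begin{proof}
We have $\G(W^p)-W=\G(W^p-\sum B_i^p)+\sum\G(B_i^p-U_i^p)=o(1)W$. On the ball $\|\phi/W\|_\infty\le\delta$, the map $\phi\mapsto\G((W+\phi)^p-W^p-pW^{p-1}\phi)$ has Lipschitz constant $C\delta$. Apply Lemma~\ref{lem:linear} with unit weights and the contraction principle.
\end{proof}

The \emph{force} on the $i$th bubble is
$$
F_i=-\int(\bc_i\cdot\Psi_i)\,\partial B_i\in\R^{n+1}.
$$
It satisfies $|F_i|\asymp|\bc_i|$. For the family consisting of $z$ alone, we denote the solution by $V_z$ and the force by $\Fg(z)$.

\subsection{Comparison with a subfamily}

A \emph{$\tau$-tower} is a finite sequence of bubbles $z_1,z_2,\dots$ with a common base point and $(s_{k+1}/s_k)^a\le\tau$. By \eqref{eq:epsbound}, $\eps_{kl}\le C\tau^{|k-l|}$. For small $\tau$ the scales are lacunary, so by \eqref{eq:Bbounds} any sum of the $B_k$ is pointwise at most a constant times its largest term.

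\begin{lemma}\label{lem:tower-weights}
For a $\tau$-tower and weights with $\theta_k/\theta_l\le\tau^{-|k-l|/2}$, the inequalities \eqref{eq:admissible} hold with $\eta=o(1)$ as $\tau\to0$.
\end{lemma}

\begin{proof}
The second inequality follows from $\eps_{kl}\le C\tau^{|k-l|}$. For each $\delta>0$, lacunarity gives $W^{p-1}-B_k^{p-1}\le\delta B_k^{p-1}+C_\delta\sum_{l\ne k}B_l^{p-1}$. By \eqref{eq:pair},
$$
\theta_k\G(B_l^{p-1}B_k)\le C(\theta_kB_k)^{1-\kappa}(\theta_lB_l)^\kappa\Big(\frac{\eps_{kl}\theta_k}{\theta_l}\Big)^\kappa
\le C\tau^{\kappa|k-l|/2}(\theta_kB_k+\theta_lB_l).
$$
Summation gives the first inequality with $\eta=C\delta+C_\delta\tau^{\kappa/2}$.
\end{proof}

\begin{lemma}\label{lem:compare}
There is $\eta_1>0$ with the following property. Let $\I$ be $\eta_1$-separated, and let $\I'\subset\I$ be a $\tau$-tower with $\tau\le\eta_1$. Give $\I'$ weights as in Lemma~\ref{lem:tower-weights}, and put $\theta_j=1$ for $j\notin\I'$. Suppose that
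$$
\sum_{k\in\I'}(\eps_k'/\theta_k)^\kappa\le\eta_1,\qquad\text{where }\ \eps_k'=\sum_{j\notin\I'}\eps_{kj}.
$$
Then the solutions $u,\tilde u$ and forces $F,\widetilde F$ of $\I$ and $\I'$ satisfy
$$
|u-\tilde u|\le C\omega,\qquad |F_k-\widetilde F_k|\le C\theta_k\quad(k\in\I').
$$
\end{lemma}

\begin{proof}
Write $W=X+Y$, where $Y=\sum_{\I'}B_k$. We first check that the weights are $\eta_0$-admissible. The second inequality in \eqref{eq:admissible} is immediate. The function in the first is at most
$$
\Big(X^p-\sum_{j\notin\I'}B_j^p\Big)+\sum_{k\in\I'}\theta_k(Y^{p-1}-B_k^{p-1})B_k+(W^p-X^p-Y^p).
$$
Separation and Lemma~\ref{lem:tower-weights} control the first two terms. The third is at most $\delta X^p+C_\delta\sum_kB_k^{p-1}X$ for every $\delta>0$. Now $\G(X^p)\le CX$, and \eqref{eq:pair} gives $\G(B_k^{p-1}X)\le C(\eps_k'/\theta_k)^\kappa\omega$. Choose $\delta$ and then $\eta_1$ small.

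Put $v=u-\tilde u$ and take a new small $\delta$. If $\eta_1$ is small, then both solutions equal $(1+O(\delta))W$ where $X\le\delta W$. Elsewhere $W\le\omega/\delta$. Thus
$$
|u^p-\tilde u^p-pW^{p-1}v|\le C\delta W^{p-1}|v|+C\delta^{-1}W^{p-1}\omega .
$$
For $k\in\I'$ we have $\int v\Psi_k=\int X\Psi_k=O(\theta_k)$, and for the other indices $\int v\Psi_j=O(1)$. Apply Lemma~\ref{lem:linear} to the difference of the two equations. It bounds $\|v/\omega\|_\infty+\max_k|\bc_k-\tilde\bc_k|/\theta_k$ by $C\delta\|v/\omega\|_\infty+C/\delta$. A fixed small $\delta$ gives the result.
\end{proof}

\begin{proposition}\label{prop:force}
In an $\eta$-separated family,
$$
F_i=\Fg(z_i)+\sum_{j\ne i}\partial_{z_i}\eps_{ij}+o(\eps_i).
$$
\end{proposition}

\begin{proof}
Write $B=B_i$, $X=W-B$, $V=V_{z_i}$ and $v=u-V$. Lemma~\ref{lem:compare}, with $\I'=\{i\}$ and $\theta_i=\eta_1^{-1/\kappa}\eps_i$, gives
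\begin{equation}\label{eq:vbound}
|v|\le C(X+\eps_iB).
\end{equation}
Put $D=u^p-V^p-pV^{p-1}v-X^p$. Testing the difference of the equations with $\partial B$, and using $L\,\partial B=\Psi_i$, we find
$$
F_i-\Fg(z_i)=\int X^p\,\partial B+\int D\,\partial B+\int v\,(pV^{p-1}\partial B-\Psi_i)+\sum_{j\ne i}\int(\bc_j\cdot\Psi_j)\,\partial B .
$$
The last sum is $o(\eps_i)$ because $\bc_j=o(1)$. In the third term, $|pV^{p-1}\partial B-\Psi_i|\le C\vartheta B^p$ with $0\le\vartheta\le1$ and $\int\vartheta B^{p+1}=o(1)$. This term is $o(\eps_i)$ by \eqref{eq:small} and \eqref{eq:vbound}. Separation of $\I\setminus\{i\}$ gives
$$
\int\Big|X^p-\sum_{j\ne i}U_j^p\Big|B=\int U_i^p\,\G\Big|X^p-\sum_{j\ne i}U_j^p\Big|=o(1)\int U_i^pX=o(\eps_i).
$$
Hence the first term is $\sum_{j\ne i}\partial_{z_i}\eps_{ij}+o(\eps_i)$, and $\int X^pB\le C\eps_i$.

It remains to estimate $D$. Fix a small $\delta$, put $\delta'=\delta+\delta^{p-1}$, and let $\eta$ be small in terms of $\delta$. Where $X\le\delta B$, Taylor's formula and \eqref{eq:vbound} give $|D|\le C\delta'B^{p-1}(X+\eps_iB)$. Where $X\ge B/\delta$, we have $u=(1+O(\delta))X$ and $|D|\le C\delta'X^p$. These two regions contribute at most $C\delta'\eps_i$. In the remaining region $|D|\le C_\delta B^{p-1}X$. Since $\int_{\{X>\delta B\}}B^{p+1}\le C\eps_i/\delta=o(1)$, this region contributes $o(\eps_i)$ by \eqref{eq:small}. As $\delta$ is arbitrary, the proof is complete.
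\end{proof}

\section{The geometric force}\label{sec:geo}

Let $q=\max\{2,\lfloor a\rfloor+1\}$ and $\mathfrak h(t)=\sum_d|H_d|t^d+t^q$. The size of the geometry at $x$ and scale $r$ is measured by
$$
N(x,r)=r^{2a}+\sum_{2\le d<a}|H_d|^2r^{2d}+|H_a|^2r^{2a}\log(1/r),
$$
where the last term is present only if $a\ge2$ is an integer. Direct integration gives
\begin{equation}\label{eq:N}
N(x,r)\asymp\int_{|y|<2}\mathfrak h(|y|)^2\,|y|^{-2}\,\frac{r^{2a}}{(r+|y|)^{4a}}\,dy .
\end{equation}
In this section $r\to0$, $N=N(x,r)$, and $(s/r,\zeta)$ ranges over a fixed compact box in $(0,\infty)\times\R^n$. Estimates are uniform in $x$ unless $x$ is said to be fixed.

\subsection{The reduced action of one bubble}

Let $\mathcal A_g(u)=\int(\frac12uLu-\frac1{p+1}|u|^{p+1})$, and let $\mathcal A_0$ be the action of a Euclidean bubble. Put $U=U_z$, $e=LU-U^p$ and $L_z=L-pU^{p-1}$. For $j\le2$ we have $|\partial^je|\le C\mathfrak h|y|^{-2}\U_z$. Hardy's inequality and \eqref{eq:N} give
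\begin{equation}\label{eq:e}
\|\partial^je\|_{H^{-1}}\le C\|\,|y|\,\partial^je\|_{L^2}\le C\sqrt N .
\end{equation}
Also $\mathcal A_g(U)-\mathcal A_0=\frac12\int eU+O(r^n)$. Since $\det g=1$, the part of $\int eU$ linear in $h$ is a constant multiple of
$$
\int h_{ij}\Big(\frac{n-2}{4(n-1)}\partial_i\partial_j(U^2)-\partial_iU\,\partial_jU\Big).
$$
Where $\chi=1$, the bracket is a multiple of $\delta_{ij}$, and the integrand vanishes. We record the consequence.
\begin{itemize}
\item[$(*)$] Up to $O(r^n)$, $\int eU$ is the integral of a quadratic form in $\U_z$ and its first two derivatives, with coefficients independent of $z$. The integrand is bounded by $C\mathfrak h^2|y|^{-2}\U_z^2$, and on $|y|\le1$ it is at least quadratic in $h$.
\end{itemize}
In particular $|\partial^j(\mathcal A_g(U)-\mathcal A_0)|\le CN$ for $j\le2$.

By the nondegeneracy of the bubble \cite{BE} and the usual compactness argument, $L_z$ is uniformly invertible from $\{\phi\in H^1:\int\phi\Psi_z=0\}$ to $H^{-1}$ modulo the span of $\Psi_z$. Define $\phi_1$ and $f$ by
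$$
L_z\phi_1+e=\bc^1\cdot\Psi_z,\qquad\int\phi_1\Psi_z=0,\qquad
f(z)=\mathcal A_0-\mathcal A_g(U)-\frac12\int e\phi_1 .
$$
Differentiating this linear problem and using \eqref{eq:e} gives
\begin{equation}\label{eq:fC2}
|\partial^jf|\le CN\qquad(j\le2).
\end{equation}

\begin{lemma}\label{lem:gradient}
$\Fg=\partial f+o(N)$.
\end{lemma}

\begin{proof}
Put $V=V_z$ and $\phi=V-U$. Since $B_z-U=-\G e$, we have $\|\phi\|_{L^{p+1}}=o(1)$. Thus the function $V^p-U^p-pU^{p-1}\phi$ has $H^{-1}$ norm $o(\|\phi\|_{H^1})$. Using $\partial B_z-\partial U=-\G\partial e$, we also get
$$
\int\phi\Psi_z=-\int e\,\partial B_z=-\partial\mathcal A_g(U)+O(N)=O(N).
$$
It follows that $\phi=\phi_1+o(\sqrt N)$ in $H^1$. We have $L_z\partial U=\partial e$ and $|\partial U|\le CU$. A Taylor expansion, whose remainder is $O(\|\phi\|_{H^1}^{2+\min\{1,p-1\}})$, now gives
$$
\int(LV-V^p)\,\partial U=\partial\mathcal A_g(U)+\int\phi_1\partial e-\frac12\int\partial(pU^{p-1})\,\phi_1^2+o(N).
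$$
Differentiate $\mathcal A_0-f=\mathcal A_g(U)+\int e\phi_1+\frac12\int\phi_1L_z\phi_1$. The result is the sum of the same three terms and $-\int\partial(\bc^1\cdot\Psi_z)\phi_1$, where $\bc^1$ is held fixed. Testing the equation for $\phi_1$ with $\partial U$ gives $\bc^1=O(N)$, so the extra term is $O(N^{3/2})$. Hence $\int(LV-V^p)\,\partial U=-\partial f+o(N)$. In particular the coefficient in \eqref{eq:projected} is $O(N)$, and replacing $\partial U$ by $\partial B_z$ costs $O(N^{3/2})$.
\end{proof}

\subsection{The leading terms}

For a trace-free symmetric tensor $\kk$ on $\R^n$, put
$$
\|\kk\|_z^2=\int\sum_{j\le2}(\lambda+|y-\xi|)^{2j-2}|\nabla^j\kk|^2\,\U_z^2 .
$$
This is finite for polynomials of degree less than $a$. Let $e'$ be the coefficient of $t$ in $L_{e^{t\kk}}\U_z$. Let $\mathcal R$ be the coefficient of $t^2$ in the density of $\int\U_zL_{e^{t\kk}}\U_z$, written in gradient form. Let $\phi'\in\dot H^1(\R^n)$ solve the Euclidean version of the problem for $\phi_1$, with source $e'$. Define
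$$
Q_z(\kk)=-\frac12\int\mathcal R-\frac12\int e'\phi' .
$$
This is a quadratic form bounded by $C\|\kk\|_z^2$, and $Q_z(\kk)$ is the value on $\kk(\xi+\lambda\,\cdot)$ of the form for $(\xi,\lambda)=(0,1)$.

\begin{lemma}\label{lem:Q}
Let $H_d\ne0$ be a homogeneous polynomial symmetric tensor of degree $d\ge2$, with $\tr H_d=0$ and $H_dy=0$. If $d<a$, then $Q_z(H_d)$ is a homogeneous polynomial of degree $2d$ in $(\xi,\lambda)$, positive for $\lambda>0$. If $d=a$, then $Q_z(\chi H_a)\ge cr^{2a}\log(1/r)$ for small $r$, with $c>0$ depending on $H_a$.
\end{lemma}

\begin{proof}
Suppose first that $\kk$ is smooth and compactly supported. The linear term of the action vanishes for every $z$, as above, so $\int e'\partial\U_z=0$. Thus $\phi'$ solves its equation with no multiplier, and $-Q_z(\kk)$ is the coefficient of $t^2$ in $\mathcal A_{e^{t\kk}}(\U_z+t\phi')$. This action is a positive multiple of the Einstein--Hilbert functional, with a volume term, of the metric $(\U_z+t\phi')^{2/a}e^{t\kk}$ on $\Sph^n$. At $t=0$ that metric is round, of curvature $4$, and is a critical point. The Hessian vanishes on Lie derivatives and makes conformal and transverse trace-free variations orthogonal \cite[Section~4.G]{Besse}. The equation for $\phi'$ annihilates the conformal part. As in \cite[Section~7]{CM}, we obtain
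$$
Q_z(\kk)=c_n\int_{\Sph^n}\big(|\nabla\kk^{\rm TT}|^2+8|\kk^{\rm TT}|^2\big)
\ge c\int_{\R^n}\frac{\U_z^2\,|\kk^{\rm TT}|^2}{(\lambda+|y-\xi|)^2}\,dy,
$$
with $c_n>0$. Here $\kk^{\rm TT}$ is the transverse trace-free part, viewed as an endomorphism. The last step is Hardy's inequality at the pole of the sphere. On $\R^n$, the difference $\kk-\kk^{\rm TT}$ has the form $\mathcal L_Xg_{\rm e}+2\psi g_{\rm e}$. Hence $\kk$ and $\kk^{\rm TT}$ have the same linearized Weyl tensor.

The linearized Weyl tensor of $H_d$ is nonzero. Otherwise, since $n\ge6$ here, the linearized Weyl--Schouten theorem gives $H_d=\mathcal L_Xg_{\rm e}+2\psi g_{\rm e}$ with homogeneous polynomials $X,\psi$ of degrees $d+1,d$. The conditions $H_dy=0$ and $\tr H_d=0$ then give, as in \cite{CM},
$$
d(d+1)X=|y|^2\nabla\psi-2d\psi y,\qquad |y|^2\Delta\psi+(n-2)d(d-1)\psi=0 .
$$
The operator $|y|^2\Delta$ has nonnegative eigenvalues on homogeneous polynomials, so $\psi=0$ and $H_d=0$, a contradiction.

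Pairing the linearized Weyl tensor with a fixed test tensor and scaling, we get $\int_{t<|y|<2t}|\kk^{\rm TT}|^2\ge ct^{2d+n}$ whenever $\kk=H_d$ on that annulus. For $d<a$, apply this on one annulus to $\kk=\chi(\cdot/\ell)H_d$ and let $\ell\to\infty$. This proves positivity, and the covariance of $Q_z$ gives the polynomial form. For $d=a$, each dyadic annulus between $r$ and $1$ contributes at least $cr^{2a}$.
\end{proof}

We quote the following from \cite[Lemma~2.1]{CM}; it rests on the positive mass theorem with rigidity in all dimensions \cite{BW,KWW}. Suppose $H=0$ at $x$, and write $\gamma G_{g_x}(x,\cdot)=|y|^{-2a}+\beta$. Then the spherical averages of $\beta$ satisfy
\begin{equation}\label{eq:mass}
\bar\beta(t)\to\mathfrak a,\qquad t\bar\beta'(t)\to0\qquad(t\to0),
\end{equation}
and $\mathfrak a>0$ unless $(M,[g])$ is the round conformal sphere. The additional conformal factor $1+O(|y|^{2n})$ in \eqref{eq:gauge} does not affect this statement. On the sphere, $\beta=0$ in our coordinates.

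\begin{lemma}\label{lem:leading}
\begin{enumerate}[label=\rm(\roman*)]
\item Along any sequence of pairs $(x,r)$ with $r^{2a}=o(N)$, we have $f(z)=Q_z(\chi H)+o(N)$.
\item Fix $x$, and suppose $H_d=0$ for all $d<a$. Then $f(z)=b(r)\lambda^{2a}+o(N)$, where $b(r)$ does not depend on $z$. If $H=0$, then $b(r)$ tends to a positive dimensional multiple of $\mathfrak a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The term $t^q$ in $\mathfrak h$, and any fixed region $|y|>\rho$, contribute $O(r^{2a})=o(N)$ to \eqref{eq:N}. Choose $\rho\to0$ so slowly that $\rho/r\to\infty$ and this region still contributes $o(N)$. Take $\kk=\chi H$. By $(*)$, $\int eU=\int\mathcal R+o(N)$. Both $e$ and $e'$ differ from $e'1_{\{|y|<\rho\}}$ by $o(\sqrt N)$ in the weighted norm of \eqref{eq:e}. By its equation, $\phi'$ is then within $o(\sqrt N)$ in $\dot H^1$ of a function harmonic on $|y|>\rho$. Its energy on $|y|>\sqrt\rho$ is therefore $o(N)$. Cutting off $\phi'$ at radius $\sqrt\rho$ solves the problem for $\phi_1$ on $M$ up to $o(\sqrt N)$. Hence $\int e\phi_1=\int e'\phi'+o(N)$.

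(ii) Now the region $|y|<\ell r$ contributes $o(N)$ to \eqref{eq:N}, for each fixed $\ell$. Choose $\rho$ with $\rho/r\to\infty$ so slowly that $|y|<\rho$ contributes $o(N)$. On $|y|>\rho$, the function $\U_z$ and its first two derivatives agree with those of $\lambda^a|y|^{-2a}$ up to relative errors $o(1)$. Put $\Gamma_0=\chi|y|^{-2a}$, and let $e_*=L\Gamma_0$ away from $x$. Then
$$
e=\lambda^ae_*1_{\{|y|>\rho\}}+o(\sqrt N)\quad\text{in }H^{-1}.
$$
After rescaling by $r$, the functions $\G e/\sqrt N$ tend weakly to zero, because any limit is harmonic and lies in $\dot H^1(\R^n)$. By compactness of multiplication by $\U^{p-1}$, it follows that $\phi_1=-\G e+o(\sqrt N)$. Thus
$$
f=\frac12\int e\,\G e-\frac12\int eU+o(N),
$$
and $(*)$ shows that this has the stated form.

Suppose $H=0$, so that $N=r^{2a}$ and $e_*\in H^{-1}\cap L^1$. To compute $b$, take $\zeta=0$ and $s=r$. By \eqref{eq:gauge}, on $|y|\le1$ the function $e$ is a constant multiple of $R_g\U_z$, up to $O(|y|^{2n-2}\U_z)$. Again by \eqref{eq:gauge}, the spherical averages of $\partial_i\partial_jh_{ij}$ are $O(|y|^{2n-2})$, so those of $R_g$ are $O(|y|^{2q-2})$. Since $q>a$, dominated convergence in the radial variable gives
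$$
\lim_{r\to0}b(r)=-\frac12\lim_{t\to0}\int_{M\setminus\{|y|<t\}}e_*\Gamma,\qquad
\Gamma=\Gamma_0-\G e_*=\gamma G(x,\cdot).
$$
By Green's formula, the last integral equals $-|\Sph^{n-1}|\,(2a\bar\beta+t\bar\beta')/(n(n-2))+o(1)$. Now apply \eqref{eq:mass}.
\end{proof}

By \eqref{eq:fC2} and interpolation on a slightly larger box, both expansions in Lemma~\ref{lem:leading} may be differentiated once with error $o(N)$.

\subsection{The choice of scale}

For $\beta>0$, call a vector field $F=(F^{\rm s},F^{\rm c})$ \emph{$\beta$-transverse at $(s,R)$} if, at the scale $s$,
$$
F^{\rm s}\ge\beta\ \text{ for }|\zeta|\le R,\qquad
\dist\big(F^{\rm c},[0,\infty)\zeta\big)\ge\beta\ \text{ for }|\zeta|=R .
$$

\begin{proposition}\label{prop:geo}
Fix $x_*\in M$. There are $R_0\ge1$ and $c_0>0$ such that the following hold for all small $r$.
\begin{enumerate}[label=\rm(\roman*)]
\item $|\Fg(z)|\le CN(x,s)$ for every bubble of scale $s\le r$.
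\item If $x\in M$ and $N(x,r)>r^{3a/2}$, then $\Fg$ is $c_0N(x,s)$-transverse at some $(s,R)\in[c_0r,r]\times[1,R_0]$.
\item If $(M,[g])$ is not the round conformal sphere, then at $x_*$ the field $\Fg$ is $c_0N(x_*,r)$-transverse at $(r,R)$ for some $R\in[1,R_0]$.
\item On the round conformal sphere, $\Fg=o(N(x_*,s))$ at $x_*$ as $s\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (i) and (iv) follow from \eqref{eq:fC2} and Lemmas~\ref{lem:gradient} and~\ref{lem:leading}(ii).

Let $\Phi$ be a homogeneous polynomial in $(\xi,\lambda)$ of degree $k>0$, positive for $\lambda>0$. Then $\Phi=s^k\Theta(\zeta)$, where $\Theta$ is a positive rational function that tends to zero at infinity. The semialgebraic set $\{\zeta:\nabla\Theta\in[0,\infty)\zeta\}$ is bounded. Otherwise the curve selection lemma \cite{Milnor} gives a $C^1$ curve in it along which $|\zeta|$ increases to infinity. Then $\Theta$ would be nondecreasing along this curve, which is impossible. Thus $\partial\Phi$ is $cs^k$-transverse at $(s,R)$ for one large $R$, some $c>0$ and all $s$.

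For (ii), put $H_<=\sum_{d<a}H_d$ and $N_<=\sum_{d<a}|H_d|^2r^{2d}$. The hypothesis gives $N_<\asymp N$ and $\|\chi H-H_<\|_z^2\le Cr^{2a}\log(1/r)=o(N)$. Hence
$$
\Fg(z)=N_<\,\partial Q_{z/r}(\widehat H)+o(N),\qquad \widehat H=N_<^{-1/2}H_<(r\,\cdot).
$$
Here $z/r$ has parameters $(s/r,\zeta)$, and $\widehat H$ lies on the unit sphere of a finite-dimensional space of polynomial tensors. For each element of this sphere, apply the preceding paragraph and Lemma~\ref{lem:Q} to its part of lowest degree. That part dominates $Q$ as the scale tends to zero. So $\partial Q(\widehat H)$ is transverse at some $(\hat s,R)$ with $\hat s\le1$, and the same pair works for nearby $\widehat H$. By compactness, finitely many pairs suffice. They are determined by $Q$ alone, and we take the box of this section to contain them. This proves (ii), with $s=\hat sr$.

For (iii), suppose first that $H_<\ne0$ at $x_*$, and let $H_d$ be its part of lowest degree. Then $\Fg=\partial Q_z(H_d)+o(N)$ and $N\asymp r^{2d}$. If $H_<=0$, then $\Fg=b(r)\,\partial(\lambda^{2a})+o(N)$, and $b(r)r^{2a}\ge cN$. The last inequality follows from Lemmas~\ref{lem:Q} and~\ref{lem:leading}(i) when $H_a\ne0$, and from $\mathfrak a>0$ when $H=0$. In both cases the polynomial argument applies.
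\end{proof}

\section{The forces along a tower}\label{sec:towers}

Consider an $\eta$-separated family that contains a $\tau$-tower $z_1,\dots,z_{J+1}$ at $x$. Let $\I_{\rm out}$ index its other bubbles, and assume
\begin{equation}\label{eq:tower-hyp}
N(x,s_1)+s_1^a\sum_{j\in\I_{\rm out}}B_j(x)\le\tau .
\end{equation}
Define the \emph{tensions} $T_k=\gamma(\lambda_{k+1}/s_k)^a$. In this section $o(\cdot)$ refers to $\eta,\tau\to0$ and is uniform in $J$.

By \eqref{eq:epsbound}, the total interaction of $z_k$ with $\I_{\rm out}$ is at most $C\tau^k$. For $k\ge2$ we have $N(x,s_k)=o(N(x,s_1))$, so $\Fg(z_k)=o(\tau)$. Also $B_{k-1}(x)=(1+o(1))s_{k-1}^{-a}$. Proposition~\ref{prop:force} and Lemma~\ref{lem:interaction} therefore give
\begin{align}
F_1&=\Fg(z_1)+\sum_{j\in\I_{\rm out}}\partial_{z_1}\eps(z_1,z_j)-aT_1\mathbf e_0+o(\tau),\label{eq:F1}\\
F_k&=aT_{k-1}\Big(1,\frac{-2\zeta_k}{1+|\zeta_k|^2}\Big)-aT_k\mathbf e_0+o(\tau)\qquad(2\le k\le J).\label{eq:Fk}
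\end{align}
The errors in \eqref{eq:Fk} could accumulate along a long tower. A Pohozaev identity shows that they do not.

\begin{proposition}\label{prop:conservation}
If $l\le J$ and $F_2=\dots=F_l=0$, then $T_l=T_1+o(\tau)$, uniformly in $l$.
\end{proposition}

\begin{proof}
For $l<n$ this follows from \eqref{eq:Fk}. For $l\ge n$ it remains to compare $T_l$ with $T_{n-1}$. Let $\I'=\{n,\dots,l\}$, with solution $\tilde u$, coefficients $\tilde\bc_k$ and forces $\widetilde F_k$, and put $Y=\sum_{\I'}B_k$.

Let $m_k=1+\min\{k-n,l-k\}$ and $\theta_k=\tau^{m_k/2}$. Then $\eps_k'\le C\tau^{m_k}$, so Lemma~\ref{lem:compare} applies. Since $F_k=0$, it gives $|\widetilde F_k|\le C\tau^{m_k/2}$. The indices with $m_k\ge3$ thus contribute $O(\tau^{3/2})$ in total. There are at most four other indices. For these, apply Proposition~\ref{prop:force} to both families:
$$
\widetilde F_k=-\sum_{j\notin\I'}\partial_{z_k}\eps_{kj}+o(\tau).
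$$
Only the pairs $(n,n-1)$ and $(l,l+1)$ contribute more than $O(\tau^2)$. By Lemma~\ref{lem:interaction},
\begin{equation}\label{eq:sumF}
\sum_{\I'}|\widetilde F_k|\le C\tau,\qquad \sum_{\I'}\widetilde F_k^{\rm s}=a(T_l-T_{n-1})+o(\tau).
\end{equation}

Now multiply the equation for $\tilde u$ by $\chi\mathcal D\tilde u$, where $\mathcal D=y\cdot\nabla+a$. For the Euclidean metric, $(L\tilde u-\tilde u^p)\mathcal D\tilde u$ is a divergence. Since $h=O(|y|^2)$, integration by parts gives, with $d=d(x,\cdot)$,
$$
\Big|\int\chi\,(L\tilde u-\tilde u^p)\,\mathcal D\tilde u\Big|
\le C\int_M\big(d^2|\nabla\tilde u|^2+\tilde u^2+d^2\tilde u^{p+1}\big)\le C\int_MY^2\le Cs_n .
$$
For the middle inequality, test $|L\tilde u|\le CY^p$ with $d^2\tilde u$ and use $Y\le Cd^{-a}$. For the last, use $Y\le C\min\{d^{-a},s_n^ad^{-2a}\}$. Moreover $s_n\le\tau^{(n-1)/a}\le\tau^2$.

The integral on the left equals $\sum_k\tilde\bc_k\cdot\int\chi\Psi_k\mathcal D\tilde u$. Move $\mathcal D$ onto $\chi\Psi_k$; the resulting function is $O(B_k^p)$. We have $\tilde u=(1+o(1))B_k+O(Y-B_k)$ and $\mathcal D\U_{z_k}=-s\partial_s\U_{z_k}$. Hence
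$$
\int\chi\Psi_k\mathcal D\tilde u=-\int\Psi_k\,s\partial_sB_k+o(1),
$$
uniformly in $k$. It follows that $\sum\widetilde F_k^{\rm s}=o(1)\sum|\widetilde F_k|+O(\tau^2)$. Together with \eqref{eq:sumF}, this gives $T_l=T_{n-1}+o(\tau)$.
\end{proof}

\section{The finite-dimensional equations}\label{sec:final}

Assume (c), and exclude the sphere with one point. The construction uses a large constant $K$ and a small constant $\sigma$. We fix $K$ in Section~\ref{sec:balance}, independently of $\sigma$, and then choose $\sigma$. Here $o(1)$ refers to $\sigma\to0$ with $K$ fixed. It is uniform over all stages, all truncations and all values of the unknowns.

\subsection{The configuration}

We choose, in successive stages, base points $x_i\in\Lambda$, first scales $s_i$ and radii $R_i\in[1,R_0]$. Each stage has finitely many base points. Put $N_i=N(x_i,s_i)$. Over $x_i$ we shall place a tower of bubbles $z_{i,k}$ with $s_{i,1}=s_i$ and
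\begin{equation}\label{eq:allowed}
|\zeta_{i,k}|\le R_i,\qquad \big(N_i/(\gamma K)\big)^{1/a}\le s_{i,k+1}/s_{i,k}\le\tfrac12 .
\end{equation}
The choices below are made uniformly over all towers that satisfy \eqref{eq:allowed}.

\emph{First stage.} Outside the round class, choose one point $x_*\in\Lambda$, put $\rho=1$, and take $R_i$ from Proposition~\ref{prop:geo}(iii). In the round class, choose two points of $\Lambda$, let $\rho$ be their distance, and put $R_i=1$. The first scales are $s_*=\sigma\rho$. The measure of this stage is $\mu=\rho^a\sum\delta_{x_i}$.

\emph{Stage $m\ge2$.} Let $S$ be the finite set of earlier base points. By \eqref{eq:allowed}, there is $b_m>0$ smaller than every possible $m$th scale of every earlier tower. Put
$$
\Lambda_m=\{y\in\Lambda:\dist(y,S)\ge b_m\}.
$$
If $\Lambda_m$ is empty, the stage is empty. Otherwise take $\mu=\mu_\rho=\sum\mu_i\delta_{x_i}$ from Lemma~\ref{lem:equilibrium} for $E=\Lambda_m$, and put $r_i=\sigma\mu_i^{1/a}\le\sigma\rho$. If $N(x_i,r_i)\le r_i^{3a/2}$, put $(s_i,R_i)=(r_i,1)$. Otherwise take $(s_i,R_i)$ from Proposition~\ref{prop:geo}(ii). In both cases $c_0r_i\le s_i\le r_i$.

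Let $X$ denote the sum of the functions $B_j$ over the earlier stages, and $Y$ the sum over stage $m$. Then $X\ge cs_*^a$ on $M$. On $\{\dist(\cdot,S)\ge b_m/2\}$, the function $X$ is bounded independently of $\rho$. On the complement, $Y\le Cb_m^{-2a}\mu(M)$. Also $\int Y\le C\mu(M)$, and $\mu(M)\to0$ as $\rho\to0$. Thus $\min\{X,Y\}$ stays bounded and tends to zero in $L^1$, and $\|\G(\min\{X,Y\}^{p-1})\|_\infty\to0$. We may therefore take $\rho$ so small that the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item $\mu(M)\le2^{-m}$, $\rho<2^{-m}$, and $\int_\rho^{2^{-m}}w_\mu(y,t)^{1/a}dt\ge\frac18$ for $y\in\Lambda_m$.
\item Each new tower has $s_i\le\sigma b_m$, $N_i+s_i^aX(x_i)\le\sigma$ and $s_i^{a/2}\le\sigma s_*^a$.
\item Each earlier tower has $s_i^aY(x_i)\le2^{-m}\sigma N_i$.
\item $C_{\delta}\|\G(\min\{X,Y\}^{p-1})\|_\infty\le\delta$ for $\delta=2^{-m}\sigma$.
\end{enumerate}
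In (S4), $C_\delta$ is the constant in the elementary inequality
\begin{equation}\label{eq:elementary}
(X+Y)^p-X^p-Y^p\le\delta(X^p+Y^p)+C_\delta\min\{X,Y\}^{p-1}Y\qquad(X,Y\ge0).
\end{equation}

\emph{The unknowns.} Fix an integer $J$. Keep the stages $m\le J$, and give each tower $J+1$ bubbles, with $\zeta_{i,J+1}=0$. The unknowns are
\begin{equation}\label{eq:box}
t_{i,k}\in[1/K,K],\qquad |\zeta_{i,k}|\le R_i\qquad(1\le k\le J).
\end{equation}
They determine the scales, stage by stage, as follows. Let $A_i$ be the sum of $B_j(x_i)$ over all bubbles of earlier stages and over the first bubbles of the other towers in the same stage. Put
$$
\tau_i=N_i+s_i^aA_i,
$$
and define $s_{i,k+1}$ by requiring the tension $T_{i,k}$ to equal $t_{i,k}\tau_i$.

The first bubbles of the same stage contribute at most $C\sigma^{2a}\rho^aw_\mu(x_i,\rho)\le C\sigma^{2a}$ to $s_i^aA_i$. With (S2), this gives $\tau_i\le C\sigma$. Hence, by induction on the stage, each tower is a $CK\tau_i$-tower and satisfies \eqref{eq:allowed}, once $\sigma$ is small. The bubbles outside tower $i$ that are not counted in $A_i$ satisfy
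\begin{equation}\label{eq:uncounted}
s_i^a\sum B_j(x_i)=o(\tau_i).
\end{equation}
For later stages this is (S3). For the other towers of the same stage, it follows from the decay of their scales. Thus \eqref{eq:tower-hyp} holds with $\tau=CK\tau_i$.

\begin{lemma}\label{lem:separated}
For every $J$ and all values of \eqref{eq:box}, the family is $\eta$-separated with $\eta=o(1)$.
\end{lemma}

\begin{proof}
All scales are $O(\sigma)$, and each bubble of tower $i$ has total interaction $O(K\tau_i)=o(1)$. It remains to prove the first inequality in \eqref{eq:admissible} for an arbitrary subfamily.

Suppose first that the subfamily lies in one stage. Let $Y_i$ be the sum of its functions $B_j$ in tower $i$, and put $Y=\sum Y_i$. Let $\nu$ assign to $x_i$ the sum of the numbers $s_j^a$ for these bubbles, and put $w=w_\nu(\cdot,\rho)$. Then $\nu\le C\sigma^a\mu$ and $w\le CY$. If $x_i$ is a base point nearest to $y$, all the others are at distance at least $\rho/2$ from $y$. Hence $Y(y)\le Y_i(y)+Cw(y)$, and
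$$
Y^p\le(1+\delta)\sum_iY_i^p+C'_\delta\,w^p\qquad(\delta>0).
$$
Lemma~\ref{lem:KV} gives $\G(w^p)\le C\sigma^2Y$. Applying Lemma~\ref{lem:tower-weights} to each tower, we obtain $\G(Y^p-\sum B_j^p)=o(1)Y$.

For a general subfamily, add one stage at a time. Let $X$ and $Y$ be its sums over the earlier stages and over stage $m$. By induction $\G(X^p)\le CX$, and also $\G(Y^p)\le CY$, with $C$ independent of $m$. By \eqref{eq:elementary}, (S4) and \eqref{eq:3G},
$$
\G\big((X+Y)^p-X^p-Y^p\big)\le C2^{-m}\sigma\,(X+Y).
$$
So stage $m$ increases the constant in \eqref{eq:admissible} by at most $C2^{-m}\sigma$. These increments sum to $O(\sigma)$, which closes the induction.
\end{proof}

\subsection{Balancing}\label{sec:balance}

Proposition~\ref{prop:projected} now gives forces $F_{i,k}$ that are continuous functions of the unknowns.

\begin{proposition}\label{prop:balance}
There are $K$ and $\sigma$ such that, for every $J$, some choice of \eqref{eq:box} gives $F_{i,k}=0$ for all $i$ and all $k\le J$.
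\end{proposition}

\begin{proof}
Lemma~\ref{lem:interaction}(i) applies to $z_{i,1}$ and each bubble counted in $A_i$, because $s_i\le\sigma\rho$ and, after the first stage, $s_i\le\sigma b_m$. By \eqref{eq:F1}, \eqref{eq:epsbound} and \eqref{eq:uncounted},
\begin{equation}\label{eq:first}
F_{i,1}=\Xi_i-aT_{i,1}\mathbf e_0+o(\tau_i),\qquad
\Xi_i=\Fg(z_{i,1})+a\gamma A_i\lambda^a\Big(1,\frac{-2\zeta}{1+|\zeta|^2}\Big),
\end{equation}
where $\lambda,\zeta$ belong to $z_{i,1}$. We claim that there are constants $c_1,C_1>0$, independent of $K$ and of small $\sigma$, such that
\begin{equation}\label{eq:Xi}
c_1\tau_i\le\Xi_i^{\rm s}\le C_1\tau_i,\qquad
\dist\big(\Xi_i^{\rm c},[0,\infty)\zeta\big)\ge c_1\tau_i\ \text{ if }|\zeta|=R_i .
\end{equation}
Suppose first that $\Fg$ is $c_0N_i$-transverse at $(s_i,R_i)$. The first assertion is then clear. For the second, write $\Xi_i^{\rm c}=\Fg^{\rm c}-\alpha\zeta$, with $\alpha\asymp s_i^aA_i$. The distance in \eqref{eq:Xi} equals $\dist(\Fg^{\rm c},[\alpha,\infty)\zeta)$, which is at least $\max\{c_0N_i,\alpha-CN_i\}\ge c\tau_i$. In all other cases $\Fg=o(\tau_i)$ and $\tau_i\asymp s_i^aA_i$, so the second term of $\Xi_i$ gives \eqref{eq:Xi}. For the first stage on the sphere this follows from Proposition~\ref{prop:geo}(iv). For later stages it follows from $N_i\le s_i^{3a/2}\le C\sigma s_i^aA_i$, by (S2).

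Fix $K\ge\max\{4a/c_1,4C_1/a\}$, and then take $\sigma$ small. Assign $F_{i,k}^{\rm s}$ to the variable $t_{i,k}$ and $F_{i,k}^{\rm c}$ to $\zeta_{i,k}$, and take an equilibrium of this vector field on the product \eqref{eq:box}.

At $|\zeta_{i,1}|=R_i$, the vector $F_{i,1}^{\rm c}$ is neither zero nor an outward normal, by \eqref{eq:first} and \eqref{eq:Xi}. For $k\ge2$ and $|\zeta_{i,k}|=R_i$, formula \eqref{eq:Fk} gives $F_{i,k}^{\rm c}\cdot\zeta_{i,k}\le-a\tau_i/K+o(\tau_i)<0$. Hence every $\zeta_{i,k}$ is interior and every $F_{i,k}^{\rm c}$ vanishes.

By \eqref{eq:first} and \eqref{eq:Xi}, $F_{i,1}^{\rm s}$ is negative at $t_{i,1}=K$ and positive at $t_{i,1}=1/K$. So $F_{i,1}=0$, and then $t_{i,1}\in[3/K,K/3]$. Suppose that $F_{i,1},\dots,F_{i,k-1}$ vanish, where $2\le k\le J$. Proposition~\ref{prop:conservation} gives $t_{i,k-1}\in[2/K,K/2]$. By \eqref{eq:Fk},
$$
F_{i,k}^{\rm s}=a\tau_i\big(t_{i,k-1}-t_{i,k}+o(1)\big),
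$$
which points inward at both ends of $[1/K,K]$. Hence $F_{i,k}=0$, and induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (a) implies (b), and (b) implies (c) by Proposition~\ref{prop:necessary}. For the sphere with one point removed, the Euclidean metric gives (b). Statement (a) fails there, because every positive solution of $L_{\rm e}u=u^p$ on $\R^n$ is a standard bubble \cite{CGS}, whose metric is incomplete. It remains to deduce (a) from (c) in all other cases.

Let $u_J$ be the solution given by Propositions~\ref{prop:projected} and~\ref{prop:balance}, and let $W_J$ be the corresponding sum of bubbles. Then $\frac12W_J\le u_J\le2W_J$. By (S1), the sum of all the numbers $s_{i,k}^a$ is bounded independently of $J$. Only the last bubble of each tower can have a nonzero coefficient in \eqref{eq:projected}. Therefore
$$
u_J\le C\dist(\cdot,\Lambda)^{-2a},\qquad
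|Lu_J-u_J^p|\le C2^{-J}\dist(\cdot,\Lambda)^{-2a-4}.
$$
By \eqref{eq:allowed} and elliptic estimates, we may pass to a subsequence along which the parameters of each bubble converge and $u_J$ converges locally uniformly on $M\setminus\Lambda$. The limit $u$ is a smooth solution of $Lu=u^p$, and
\begin{equation}\label{eq:lower}
u\ge c\sum_{i,k}\frac{s_{i,k}^a}{(s_{i,k}+d(x_i,\cdot))^{2a}} .
\end{equation}
In particular $u$ has a positive lower bound.

Fix $y\in\Lambda$, and let $\ell(t)$ be the infimum of $u^{1/a}$ over the points of $M\setminus\Lambda$ at distance $t$ from $y$. Let $m\ge2$. Suppose first that $y\in\Lambda_m$, and let $\mu,\rho$ belong to stage $m$. The first bubbles of that stage in \eqref{eq:lower} give $\ell(t)\ge c\sigma w_\mu(y,t)^{1/a}$ for $t\ge\rho$. By (S1), $\int_0^{2^{-m}}\ell\ge c\sigma$. If $y\notin\Lambda_m$, then some earlier tower has $d(y,x_i)<b_m\le s_{i,m}\le2^{-m}$. Its $m$th bubble gives $\ell(t)\ge c/s_{i,m}$ for $t\le s_{i,m}$, and the same lower bound follows. Thus
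$$
\int_0^{2^{-m}}\ell(t)\,dt\ge c\sigma\qquad\text{for every }m\ge2,
$$
with $c$ independent of $m$. Consequently $\ell$ is not integrable near zero.

A divergent curve of finite length for $u^{2/a}g$ would have finite $g$-length, and so would converge to a point $y\in\Lambda$. Its length would then be at least $\int_0^{t_0}\ell=\infty$ for some $t_0>0$, a contradiction. Hence $4u^{2/a}g$ is a complete metric on $M\setminus\Lambda$ with scalar curvature $n(n-1)$.
\end{proof}

\end{document}
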